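\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\rs}{\sideset{}{'}\sum}
\newcommand{\one}{\mathbf 1}

\title[Low temperature CLT for multi-overlaps]{Gaussian Fluctuations of Multi-overlaps in the Low Temperature Phase of the Sherrington-Kirkpatrick Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finitely many multi-overlaps in the phase of full replica symmetry breaking of the SK model and of its block (Kac) versions, in an arbitrarily weak Parisi ordering field. Given the ultrametric tree of the replicas, they are jointly Gaussian on the scale $N^{-1/2}$, at every temperature and external field in this phase. The covariance is obtained by inverting the Hessian at Parisi's solution, which we prove to be stable. It has the infrared singularities $|p|^{-2}$, $|p|^{-3}$ and $|p|^{-4}$ predicted by De Dominicis and Kondor.
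\end{abstract}
\maketitle

\section{Introduction}

The cavity method, as developed in \cite{Tal-book}, describes the high temperature phase of the SK model down to the scale of its fluctuations. The low temperature phase is described by Parisi's solution \cite{Guerra,Tal-Parisi}. Fluctuations around that solution have been computed in physics since the work of De Dominicis and Kondor \cite{DK}. The aim of this paper is to prove a central limit theorem for them.

Recall that the SK model gives a configuration $\sigma\in\{-1,1\}^N$ the weight
\[
\exp\Big(\frac{\beta}{\sqrt{2N}}\sum_{i,j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i\Big),
\]
where the $g_{ij}$ are independent standard Gaussians. For replicas $\sigma^1,\dots,\sigma^n$ and $S\subseteq[n]$, the multi-overlap is
\[
R_S=\frac1N\sum_{i=1}^N\prod_{a\in S}\sigma_i^a .
\]
For small $\beta$, Talagrand \cite{Tal-book} and Guerra and Toninelli \cite{GT} proved that the overlaps $R_{ab}$ have Gaussian fluctuations of order $N^{-1/2}$. Crawford \cite{Crawford} found the joint law of all the $R_S$.

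At low temperature $R_S$ is not close to a constant. It is close to a function $q_S$ of the tree on which the replicas sit, so the question concerns the law of $\sqrt N(R_S-q_S)$ given the tree. Parisi's solution is only marginally stable, and an ordering field is needed to obtain a finite answer. We use the field of Guerra's interpolation: an arbitrarily small part $\tau>0$ of the variance $\beta^2$ is carried by a Ruelle cascade built from the Parisi measure. We also allow the spins to form finitely many interacting blocks, so that the overlap has spatial Fourier modes.

We show that the multi-overlaps are then jointly Gaussian. All joint moments converge, with the same error as at high temperature. For the nonconstant spatial modes the covariance has a finite limit as $\tau\to0$. At small momentum $p$ it behaves as $|p|^{-2}$ at the largest overlap, as $|p|^{-3}$ at intermediate overlaps, and as $|p|^{-4}$ at overlap zero. These are the three exponents of \cite{DK,DKT}. The limit $N\to\infty$ is always taken first, and we make no claim about the system with $\tau=0$ exactly.

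The proof is by the method of moments. At high temperature the cavity equations for overlaps form a small linear system. Here they form an integral equation on trees, and two further ingredients are needed. The first is a solution of this equation, which rests on writing the nonlocal part of the Hessian as a covariance matrix. The second is exponential concentration of the overlap at every level of a continuous tree.

Section 2 states the results and Section 3 gives the cavity expansion. Sections 4 and 5 identify the covariance and the moments, and Section 6 computes the exponents. The concentration bound is proved in the Appendix.

Finally, we mention related work. The overlap CLT was extended to the whole open de Almeida--Thouless region in \cite{KN}, and the critical law at $h=0$ was found in \cite{DH}. At low temperature, Aronow and Lopatto identified the limiting overlap array \cite{AL2} and gave polynomial bounds on the finite-size error of the free energy \cite{AL1}. We use Lopatto's description of the Parisi measure \cite{L1,L2}. The diagonalization in Section 4 is a form of the replica Fourier transform \cite{DCT}. Stability of the Hessian was computed near the critical temperature in \cite{DK}, and in the longitudinal directions it corresponds to the convexity theorem of Auffinger and Chen \cite{AC2}. The functional used in the Appendix comes from their control representation, in a martingale form close to \cite{Mourrat}.

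\section{Notation and Results}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ for a two-sided bound. Constants never depend on $N$.

\subsection*{The Parisi solution}
Fix $\beta>0$ and $h\ge0$. For a probability measure $\mu$ on $[0,1]$ let $\zeta(s)=\mu([0,s])$, and solve
\begin{align*}
&\partial_s\varphi+\tfrac{\beta^2}2(\varphi''+\zeta\varphi'^2)=0,&&\varphi(1,y)=\log2\cosh y,\\
&dX_s=\beta^2\zeta\varphi'(s,X_s)\,ds+\beta\,dW_s,&&X_0=h.
\end{align*}
The spatial derivatives of $\varphi$ are bounded uniformly in $\mu$ and continuous in $\mu$, and $\varphi''>0$ \cite{AC1}. The process $M_s=\varphi'(s,X_s)$ is a martingale. Put $\Gamma(s)=\E M_s^2$, so that $\Gamma'(s)=\beta^2\E\varphi''(s,X_s)^2$.

From now on $\mu$ is the Parisi measure. It is the minimizer of $\varphi(0,h)-\frac{\beta^2}2\int_0^1s\zeta(s)\,ds$, and the minimum $\mathcal P$ is the limiting free energy. We assume throughout that $\mu$ is not a point mass. For $h=0$ this means $\beta>1$, and for $h>0$ it means that $(\beta,h)$ lies beyond the de Almeida--Thouless line.

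\begin{theorem}[Theorem 1.1 of \cite{L1} and of \cite{L2}]
The support of $\mu$ is an interval $[q_-,q_+]$, and $\mu$ has a smooth density in its interior and an atom at $q_+$. If $h=0$ then $q_-=0$. If $h>0$ then $q_->0$ is also an atom.
\end{theorem}

The first order conditions for the minimum \cite{Chen,JT} then give
\begin{equation}\label{opt}
\Gamma(s)=s,\quad \Gamma'(s)=1\ \text{ on }[q_-,q_+],\qquad
\int_{q_+}^s(\Gamma(s')-s')\,ds'\le0\ \text{ for }s\ge q_+ .
\end{equation}
Let $q:[0,1]\to[q_-,q_+]$ be the quantile function of $\mu$. It is continuous.

\subsection*{The system}
Let $\Lambda$ be a finite set of blocks, each containing $N$ spins. Let $V$ be a symmetric, stochastic, positive semidefinite matrix on $\Lambda$. Set
\[
H(\sigma)=\sum_{u,v\in\Lambda}\sqrt{\frac{V_{uv}}{2N}}\sum_{i,j\le N}g^{uv}_{ij}\sigma_{u,i}\sigma_{v,j}.
\]
One block gives the SK model, and a discrete torus gives a Kac model. Write $\beta^2=t+\tau$ with $t\ge0$ and $\tau>0$. On $[0,q_+]\times\mathbb R^{|\Lambda|N}$ solve
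\[
\partial_s\Phi+\tfrac\tau2(\Delta\Phi+\zeta|\nabla\Phi|^2)=0,\qquad
\Phi(q_+,y)=\log\sum_\sigma e^{\sqrt tH(\sigma)+(y+h)\cdot\sigma}.
\]
A replica is obtained by running $dY=\tau\zeta\nabla\Phi\,ds+\sqrt\tau\,dW$ from $Y_0=0$, and then drawing $\sigma$ from the Gibbs measure with field $Y_{q_+}+h$.

A \emph{tree} on $n$ replicas is a symmetric array with $x_{aa}=1$, $x_{ab}\in[0,1)$ for $a\ne b$, and $x_{ac}\ge x_{ab}\wedge x_{bc}$. We call $x_{ab}$ the level of the pair. Given a tree, all replicas use the same couplings. Replicas $a$ and $b$ follow the same trajectory $Y$ until time $q(x_{ab})$ and continue independently afterwards. We write $\nu$ for the resulting expectation, including the disorder. This is the Gibbs average of Guerra's interpolation conditioned on the tree in the cascade \cite{BS,PT}.

The same construction with $X$ in place of $Y$ gives single spins $\varepsilon^a$ with conditional means $\tanh X^a_{q_+}$. Put $\varepsilon_S=\prod_{a\in S}\varepsilon^a$ and
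\[
q_S=\E\varepsilon_S,\qquad G_0(S,S')=\Cov(\varepsilon_S,\varepsilon_{S'}),\qquad \eta^u_S=R^u_S-q_S,
\]
where $R_S^u$ is the multi-overlap in block $u$. By \eqref{opt}, $q_{ab}=q(x_{ab})$.

\subsection*{Replica sums}
In the cascade, a further replica is added to a tree according to the rule
\[
\mathbb P(x_{a,n+1}\ge k)=\big(\#\{c\le n:x_{ac}\ge k\}-k\big)/n .
\]
For a bounded function $f$ of the position of a replica $c$, define
\[
\rs_cf(c)=\sum_{c\le n}f(c)-n\,\E f(n+1),
\]
where $\E$ averages over this rule. The operation is characterized by
\begin{equation}\label{mass}
\rs_c\one\{x_{ac}\ge k\}=k\qquad(a\le n,\ 0\le k\le1).
\end{equation}
It is unchanged if we add to the tree replicas on which $f$ does not depend, and iterated sums commute. We abbreviate $\sum'_{cd}=\frac12\sum'_c\sum'_{d\ne c}$.

A \emph{kernel} is a bounded Borel function $K(ab,cd)$ of the tree spanned by two unordered pairs. Kernels form a Banach algebra, with the supremum norm (up to a constant) and the product
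\[
(K\circ K')(ab,cd)=\rs_{c'd'}K(ab,c'd')K'(c'd',cd).
\]
The unit is $\one\{\{a,b\}=\{c,d\}\}$. The kernel $1-\beta^2G_0$ is the Hessian at Parisi's solution.

\begin{theorem}[The Covariance Structure]\label{T:cov}
For $0\le z<\beta^2$ the kernel $1-zG_0$ is invertible. The inverse is bounded uniformly for $z$ in compact subsets of $[0,\beta^2)$.
\end{theorem}

Section 4 diagonalizes the inverse explicitly. For any two sets of replicas define the propagator
\[
G_z(S,S')=G_0(S,S')+z\,G_0(S,\cdot)\circ(1-zG_0)^{-1}\circ G_0(\cdot,S').
\]
Write $V=\sum_\lambda\lambda P_\lambda$ for the spectral decomposition. Let $\{\mathsf Y^u_S\}$ be the centered Gaussian family with
\begin{equation}\label{covY}
\E\,\mathsf Y^u_S\mathsf Y^v_{S'}=\sum_\lambda(P_\lambda)_{uv}\,G_{t\lambda}(S,S').
\end{equation}
That this is a covariance is part of the next theorem.

\begin{theorem}[Joint Moments]\label{T:main}
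Fix $t_0<\beta^2$ and $n,k\ge1$. Uniformly over $t\in[0,t_0]$, trees on $n$ replicas, blocks $u_j$ and nonempty sets $S_j\subseteq[n]$,
\[
\Big|\nu\Big(\prod_{j\le k}\eta^{u_j}_{S_j}\Big)-N^{-k/2}\,\E\prod_{j\le k}\mathsf Y^{u_j}_{S_j}\Big|\le\frac{C}{N^{(k+1)/2}}.
\]
In particular, given the tree, $\{\sqrt N(R^u_S-q_S)\}$ converges in law to $\{\mathsf Y^u_S\}$.
\end{theorem}

\begin{corollary}\label{C}
\textup{(i)} Suppose that $V$ is irreducible and that $\tau=\tau_N\to0$ slowly enough. Then the components of $\sqrt N\eta_S$ orthogonal to the constants on $\Lambda$ converge to a Gaussian family with propagators $G_{\beta^2\lambda}$, $\lambda<1$.

\textup{(ii)} For fixed $\tau>0$, with $x_{12}=x$ in the last integral,
\begin{multline*}
\E\Phi(0,0)=N|\Lambda|\Big(\mathcal P-\frac\tau4\Big(1-2q_++\int_0^1q^2\Big)\Big)\\
-\frac14\sum_\lambda\lambda\operatorname{tr}P_\lambda\int_0^t\!\!\int_0^1G_{t'\lambda}(12,12)\,dx\,dt'+O(N^{-1/2}).
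\end{multline*}
\end{corollary}

The last result describes the approach to $z=\beta^2$. For $0<\kappa<x$, take two pairs with $x_{12}=x_{34}=x$ and $x_{13}=\kappa$, and put
\[
v_z(x,\kappa)=G_z(12,12)-G_z(12,34).
\]
This is the variance of the overlap given the history of the two replicas up to level $\kappa$.

\begin{theorem}[Infrared Behaviour]\label{T:IR}
Let $\omega=1-z/\beta^2\downarrow0$, with $x$ and $\kappa$ fixed.
\begin{enumerate}
\item If $x>1-\mu(\{q_+\})$, then $v_z(x,\kappa)\asymp\omega^{-1}$.
\item If $q_-<q(x)<q_+$ and the density of $\mu$ is positive at $q(x)$, then $v_z(x,\kappa)\asymp\omega^{-3/2}$.
\item If $h=0$ and $x_{12}=0$, then $G_z(12,12)\asymp\omega^{-2}$.
\end{enumerate}
\end{theorem}

The density condition in (2) holds on an open dense subset of $(q_-,q_+)$. On a torus where $V$ has eigenvalues $\lambda(p)$ with $1-\lambda(p)\asymp|p|^2$, the mode $p$ has $\omega\asymp\tau+|p|^2$. Letting $\tau\to0$ gives the three exponents of the Introduction.

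\section{Preliminaries}

We use the standard differentiation formula in conditional form.

\begin{lemma}\label{L:der}
Let the couplings and the variances of the cascade fields depend on a parameter $\theta$. Suppose that the covariance of the total Hamiltonian between replicas $c\neq d$ has derivative $\Delta_{cd}$, and that its variance does not depend on the configuration. Then, on every tree,
\[
\partial_\theta\nu_\theta(F)=\rs_{cd}\nu_\theta(F\Delta_{cd}).
\]
\end{lemma}

\begin{proof}
Suppose first that $q$ is a step function. Gaussian integration by parts gives the formula averaged over the tree, against any function of the tree. The law of the tree does not depend on $\theta$ \cite{BS,PT}, so the formula holds on each tree. For general $q$, approximate uniformly by step functions in the integrated identity.
\end{proof}

The a priori input is the following lemma, proved in the Appendix.

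\begin{lemma}\label{L:conc}
For $t_0<\beta^2$ and $\epsilon>0$ there is $c>0$ such that $\nu(|\eta^u_{12}|>\epsilon)\le e^{-cN}$ for all large $N$, uniformly in $t\le t_0$, $u$ and $x_{12}$.
\end{lemma}

Let $f$ be a monomial of degree $k$ in the variables $\eta^v_{S'}$. On a tree with a bounded number of replicas put
\[
\Xi_2=N^{-1/2}+\max_{v,c,d}|\eta^v_{cd}|,\qquad \Xi=N^{-1/2}+\max_{v,\,|S'|\le n\vee2}|\eta^v_{S'}|,
\]
and let $\mathcal E_k$ be the supremum of $\nu(\Xi^k\Xi_2^2)$ over such trees.

\begin{lemma}\label{L:cav}
We have
\[
\nu(\eta^u_Sf)=\frac1N\sum_{S'}G_0(S,S')\,\nu\Big(\frac{\partial f}{\partial\eta^u_{S'}}\Big)
+t\rs_{cd}G_0(S,cd)\,\nu\big((V\eta_{cd})^uf\big)+O(\mathcal E_k).
\]
\end{lemma}

\begin{proof}
In this proof $\varepsilon^a$ is the last spin of block $u$ in replica $a$. By symmetry of the sites, the left side equals $\nu((\varepsilon_S-q_S)f)$.

Define $\nu_\theta$ by multiplying the couplings of this spin by $\sqrt\theta$ and giving its cascade field the variance $(\tau+(1-\theta)t)q(x)$. Lemma \ref{L:der} applies with
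\[
\Delta_{cd}=t\,\varepsilon^c\varepsilon^d\big((VR^-_{cd})^u-q(x_{cd})\big)=O(\Xi_2),
\]
where $R^-$ omits the spin. It gives $|\partial_\theta\nu_\theta(F)|\lesssim\nu_\theta(F)$ for $F\ge0$, so all the $\nu_\theta$ are comparable. Under $\nu_0$ the $\varepsilon^a$ have the single spin law of Section 2 and are independent of the other spins.

Let $f^-$ be $f$ with the term $(\varepsilon_{S'}-q_{S'})/N$ removed from each factor $\eta^u_{S'}$. Then
\[
f=f^-+\frac1N\sum_{S'}(\varepsilon_{S'}-q_{S'})\Big(\frac{\partial f}{\partial\eta^u_{S'}}\Big)^-+O(N^{-2}\Xi^{k-2}).
\]
Expand $\nu_\theta((\varepsilon_S-q_S)f^-)$ at $\theta=0$. The constant term vanishes, the linear term is
\[
t\rs_{cd}G_0(S,cd)\,\nu_0\Big(\big((VR^-_{cd})^u-q(x_{cd})\big)f^-\Big),
\]
and the remainder is $O(\mathcal E_k)$. In the terms of order $1/N$, replace $\nu$ by $\nu_0$ and factorize. Finally return from $\nu_0$ to $\nu$ and restore the omitted spin. Since $N^{-1}\le\Xi_2^2\le\Xi\,\Xi_2$, each replacement costs $O(\mathcal E_k)$.
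\end{proof}

\section{The Covariance Structure}

We invert $1-zG_0$ for step approximations of $q$, with bounds independent of the number of steps.

Fix $J$ and put $k_j=j/J$. The \emph{cell} of a level $x<1$ is the index $y\in\{0,\dots,J-1\}$ with $k_y\le x<k_{y+1}$, and level $1$ has cell $J$. A \emph{step kernel} depends only on the cells of the levels. By \eqref{mass}, step kernels form a subalgebra.

Let $\mathfrak B_j$ be the set of classes of the relation $x_{ab}\ge k_j$. We call them clusters. By \eqref{mass}, a cluster in $\mathfrak B_j$ has $\sum'$-mass $k_j$. Write $\iota_B(ab)=\one_B(a)+\one_B(b)$.

\begin{lemma}\label{L:form}
Let $y,y'$ denote the cells of $x_{ab},x_{cd}$. Every step kernel can be written uniquely as
\begin{multline}\label{form}
K(ab,cd)=\sum_{j=0}^J\sum_{B\in\mathfrak B_j}\iota_B(ab)\iota_B(cd)\,\alpha_j(y,y')\\
+\sum_{j,l>y}\gamma_{jl}(y)\big(\one\{x_{ac}\ge k_j,\,x_{bd}\ge k_l\}+\one\{x_{ad}\ge k_j,\,x_{bc}\ge k_l\}\big),
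\end{multline}
with $\gamma_{jl}=\gamma_{lj}$.
\end{lemma}

\begin{proof}
Call the pairs parallel if, possibly after exchanging $c$ and $d$, both $x_{ac}$ and $x_{bd}$ have cells above $y$.

Suppose that they are not parallel. By ultrametricity, all cells are determined by $y,y'$ and the largest cell $i$ of a level between the two pairs. The second sum in \eqref{form} vanishes, and the first has exactly one nonzero coefficient for each $j\le i$. This determines $\alpha_0,\alpha_1,\dots$ in turn.

For parallel pairs $y=y'$, and the tree is determined by $y$ and the cells of $x_{ac}$ and $x_{bd}$. Double differences in these two cells determine $\gamma$.
\end{proof}

Define
\[
\hat\alpha_i=\sum_{j>i}k_j\alpha_j,\qquad
\hat\gamma_{ii'}(y)=\sum_{j>i,\ l>i'}k_jk_l\gamma_{jl}(y)\quad(i,i'\ge y).
\]
For $0\le i<J$ let $w_i$ be the diagonal matrix on cells with entries $1/J$ for $y<i$, $\,1/J+k_{i+1}$ for $y=i$, and $2/J$ for $y>i$. Its trace is $2$. The \emph{symbols} of $K$ are the numbers $\hat\gamma_{ii'}(y)$ and the matrices
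\[
\hat K_i=\operatorname{diag}\big(\hat\gamma_{i\vee y,\,y}(y)\big)_y-\hat\alpha_iw_i .
\]

\begin{lemma}\label{L:sym}
The symbols of a product of step kernels are the products of their symbols. All symbols of $K$ vanish if and only if $K$ depends only on $(y,y')$. The product of two such kernels is zero.
\end{lemma}

\begin{proof}
We exhibit functions of pairs on which $K$ acts by its symbols. Take two replicas whose level is in cell $i$. Let $B_1,B_2\in\mathfrak B_{i+1}$ be their clusters and put $\xi=\one_{B_1}-\one_{B_2}$. By \eqref{mass}, for the cluster $B\in\mathfrak B_j$ of a replica $a$,
\begin{equation}\label{wave}
\rs_{c\in B}\xi(c)=k_j\one\{j>i\}\,\xi(a).
\end{equation}

For a function $f$ on cells let $\Psi_f(cd)=f(x_{cd})(\xi(c)+\xi(d))$. If $B\in\mathfrak B_j$ is contained in $B_1$, then \eqref{mass} gives
\[
\rs_{cd}\iota_B(cd)\Psi_f(cd)=-k_j\Big(\int_0^1f+\int_{k_{i+1}}^1f+k_{i+1}f(i)\Big)=-k_j\operatorname{tr}(fw_i),
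\]
where $f$ is read as a diagonal matrix. The sign is reversed for $B\subseteq B_2$. For all other $B$ the contributions of $B_1$ and $B_2$ cancel. Hence the first sum in \eqref{form} maps $\Psi_f$ to $\Psi_{-\hat\alpha_iw_if}$. By \eqref{wave}, the second sum multiplies $\Psi_f(ab)$ by $\hat\gamma_{i\vee y,y}(y)$. So $K\circ\Psi_f=\Psi_{\hat K_if}$.

Next let $i,i'\ge y$. Take two such functions $\xi,\xi'$, for the cells $i,i'$, built from four replicas whose cross levels are all in cell $y$. Put $\Psi(cd)=\xi(c)\xi'(d)+\xi'(c)\xi(d)$. The first sum in \eqref{form} annihilates $\Psi$, because $\xi$ and $\xi'$ have zero mass and $x_{cd}$ is in cell $y$ on the support of $\Psi$. By \eqref{wave}, the second sum multiplies $\Psi$ by $\hat\gamma_{ii'}(y)$.

This proves multiplicativity. The symbols determine $\gamma$ and all $\alpha_j$ with $j\ge1$, which gives the second claim. The third follows from $\sum'_{cd}f(x_{cd})=0$.
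\end{proof}

Let $G_0^J$ be the single spin kernel for the step function equal to $q(k_y)$ on cell $y$. It converges uniformly to $G_0$ as $J\to\infty$. For this approximation let $\mathcal F_j$, $j<J$, be the history of one replica up to time $q(k_j)$. Let $\mathcal F_J$ include its spin $\varepsilon$, and let $\mathcal F_{-1}$ be trivial. Write $\delta_j$ for the martingale difference $\E[\,\cdot\,|\mathcal F_j]-\E[\,\cdot\,|\mathcal F_{j-1}]$. Put $M_j=\E[\varepsilon|\mathcal F_j]$, and let $\chi_j$ be the value of $\varphi''$ along the trajectory at time $q(k_j)$. It\^o's formula gives
\begin{equation}\label{chi}
\chi_i=\sum_{j>i}k_j\,\E[(\delta_j\varepsilon)^2|\mathcal F_i].
\end{equation}
Set $d_j=q(k_j)-q(k_{j-1})$ for $0<j<J$, and $d_0=d_J=1$.

\begin{lemma}\label{L:bare}
The coefficients of $G_0^J$ are
\[
\alpha_j(y,y')=\E\,g_j(y)g_j(y'),\qquad
\gamma_{jl}(y)=\E\big[\E[(\delta_j\varepsilon)^2|\mathcal F_y]\,\E[(\delta_l\varepsilon)^2|\mathcal F_y]\big],
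\]
where $g_j(y)=\frac12\delta_j(M_y^2)$ for $j\le y$, and $g_j(y)=M_y\,\delta_j\varepsilon$ for $j>y$. Consequently:
\begin{enumerate}
\item every $\hat\alpha_i$ is positive semidefinite;
\item $0\le\hat\gamma_{ii'}(y)\le\E\chi_y^2=\beta^{-2}+o(1)$, uniformly as $J\to\infty$;
\item $\alpha_j=O(d_j)$ and $\gamma_{jl}=O(d_jd_l)$;
\item $\hat\alpha_i(y',y)$ and $\hat\gamma_{i\vee y,y}(y)$ change by $O(d_y)$ when $y$ is replaced by $y-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x_{ab}$ is in cell $y$, then
\[
\varepsilon^a\varepsilon^b-\E M_y^2=\sum_{j\le y}\delta_j(M_y^2)+M_y\sum_{j>y}(\delta_j\varepsilon^a+\delta_j\varepsilon^b)+\sum_{j,l>y}\delta_j\varepsilon^a\,\delta_l\varepsilon^b .
\]
Each term is attached to one cluster or to two disjoint clusters. Terms attached to different sets of clusters are orthogonal, which gives the formulas and (1).

By \eqref{chi}, $\hat\gamma_{ii'}(y)=\E\big[\E[\chi_i|\mathcal F_y]\,\E[\chi_{i'}|\mathcal F_y]\big]$, and $\chi$ is a positive supermartingale. So (2) follows from \eqref{opt}.

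The remaining claims follow from It\^o's formula and the bounds on the derivatives of $\varphi$. Indeed, all the increments $\delta_j$ above with $j<J$ are stochastic integrals of bounded smooth functions over a time at most $d_j$, and this gives (3). For (4), the term $j=y$ of $\hat\alpha_i$ is $O(d_y)$. When $y$ is replaced by $y-1$, the variable $g_j(y)$ changes by $\frac12\delta_j((\delta_y\varepsilon)^2)$ for $j<y$, and by $\delta_y\varepsilon\,\delta_j\varepsilon$ for $j>y$. Each of these has covariance $O(d_yd_j)$ with $g_j(y')$. Finally $\hat\gamma_{i\vee y,y}(y)=\E\chi_y\chi_{i\vee y}$, which is Lipschitz in the two times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cov}]
Let $z>0$ and let $J$ be large. By Lemma \ref{L:bare}(2), the diagonal matrices
\[
D_i(y)=1-z\hat\gamma_{i\vee y,y}(y)
\]
are bounded below. The matrix symbols of $1-zG_0^J$ are $D_i+z\hat\alpha_iw_i$. Put
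\[
A_i=zw_iD_i^{-1},\qquad \Pi_i=\hat\alpha_i(1+A_i\hat\alpha_i)^{-1}.
\]
Since $\hat\alpha_i$ is positive semidefinite, $\Pi_i$ exists and $0\le\Pi_i\le\hat\alpha_i$. So its entries are bounded. Let $G^J$ be the step kernel with $\alpha^G_0=0$ and
\begin{equation}\label{prop}
\hat\gamma^G=\frac{\hat\gamma}{1-z\hat\gamma},\qquad
\hat\alpha_i^G=D_i^{-1}\Pi_iD_i^{-1}.
\end{equation}
The symbols of $1+zG^J$ are the inverses of those of $1-zG_0^J$.

We claim that $G^J$ is bounded uniformly in $J$. Its coefficients are differences of \eqref{prop}, divided by $k_j$ or $k_jk_l$. By Lemma \ref{L:bare}(3), the single and double differences of $\hat\gamma$ are $O(k_jd_j)$ and $O(k_jk_ld_jd_l)$. Hence $\gamma^G_{jl}=O(d_jd_l)$.

For $0<j<J$ we use the resolvent identity
\begin{multline*}
\Pi_{j-1}-\Pi_j=(1-\Pi_{j-1}A_{j-1})(\hat\alpha_{j-1}-\hat\alpha_j)(1-A_j\Pi_j)\\
-\Pi_{j-1}(A_{j-1}-A_j)\Pi_j .
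\end{multline*}
The first term is $O(k_jd_j)$ entrywise, because the $A_i$ have bounded trace. We also have $D_{j-1}-D_j=O(k_jd_j)$. The matrix $w_{j-1}-w_j$ has only two nonzero entries, $k_j$ at $j-1$ and $-k_j$ at $j$. By Lemma \ref{L:bare}(4) and the identity $\Pi_i=\hat\alpha_i-\Pi_iA_i\hat\alpha_i$, the entries of $\Pi_i$ and $D_i$ change by $O(d_j)$ between these two cells. So the second term is also $O(k_jd_j)$. Thus $\alpha^G_j=O(d_j)$ for $j<J$, and $\alpha_J^G=\hat\alpha^G_{J-1}$ is bounded. Since $\sum_jd_j\le3$, the claim follows.

By Lemma \ref{L:sym}, $(1-zG^J_0)\circ(1+zG^J)=1+E$ with $E$ bounded and $E\circ E=0$. So $(1+zG^J)\circ(1-E)$ is a uniformly bounded right inverse of $1-zG_0^J$. It is also a left inverse, since the algebra of step kernels has finite dimension. As $G_0^J\to G_0$ in norm, $1-zG_0$ is invertible, with the same uniform bound.
\end{proof}

The proof also shows that $G_z$, restricted to pairs, is the uniform limit of step kernels with the symbols \eqref{prop}.

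\section{The Identification of Moments}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix a monomial $f$ of degree $k$ and the tree of its replicas. Regard $\nu(\eta^u_{cd}f)$ as a function of the position of the pair $cd$ relative to this tree. Lemma \ref{L:cav} is a linear equation for this function, with operator $1-tV\otimes G_0$. Project on the eigenspaces of $V$ and apply $(1-t\lambda G_0)^{-1}$. Inserting the solution into Lemma \ref{L:cav} for a general set $S$ gives
\begin{equation}\label{stein}
\nu(\eta^u_Sf)=\frac1N\sum_{v,S'}\Big(\sum_\lambda(P_\lambda)_{uv}G_{t\lambda}(S,S')\Big)\nu\Big(\frac{\partial f}{\partial\eta^v_{S'}}\Big)+O(\mathcal E_k).
\end{equation}

We first bound the error. Let $k$ be odd. Let $b$ be $N^{-1/2}$ plus the supremum of $\nu(|\eta^u_S|^{k+1})^{1/(k+1)}$ over blocks, trees and sets of size at most $n\vee2$. By Lemma \ref{L:conc}, for each $\epsilon>0$,
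\[
\mathcal E_k\le C\epsilon\, b^{k+1}+Ce^{-c(\epsilon)N}.
\]
Taking $f=(\eta^u_S)^k$ in \eqref{stein} gives
\[
b^{k+1}\le CN^{-1}b^{k-1}+C\epsilon\,b^{k+1}+Ce^{-c(\epsilon)N}.
\]
For small $\epsilon$ this implies $b\lesssim N^{-1/2}$. Hence $\mathcal E_k\lesssim N^{-(k+2)/2}$ for every $k\ge0$.

The case $k=1$ of \eqref{stein} now exhibits \eqref{covY} as a limit of covariances. In general, \eqref{stein} is the recursion that defines the moments of this Gaussian family, with an error of the required order. The theorem follows by induction on the degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Part (i) follows from the continuity of $G_z$ on $[0,\beta^2)$ and a diagonal argument. For (ii), Guerra's sum rule \cite{Guerra} says that the first term on the right exceeds $\E\Phi(0,0)$ by
\[
\frac N4\int_0^t\!\!\int_0^1\nu_{t'}\big(\langle\eta_{12},V\eta_{12}\rangle\big)\,dx\,dt',
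\]
where $\nu_{t'}$ is the system with parameters $(t',\beta^2-t')$. Apply Theorem \ref{T:main} with $k=2$.
\end{proof}

\section{The Infrared Singularities}

\begin{proof}[Proof of Theorem \ref{T:IR}]
We use the symbols \eqref{prop} and omit errors that vanish as $J\to\infty$. Let $y$ be the cell of $x$ and $i_0$ the cell of $\kappa$. By \eqref{form},
\begin{equation}\label{vsum}
v_z(x,\kappa)=4\sum_{i_0<j\le y}\alpha^G_j(y,y)+2\sum_{j>y}\alpha^G_j(y,y)+\sum_{j,l>y}\gamma^G_{jl}(y).
\end{equation}
Summation by parts, with $k_j\ge\kappa$, gives
\begin{equation}\label{up}
v_z(x,\kappa)\lesssim\omega^{-1}+\max_{i\ge i_0}\hat\alpha^G_i(y,y).
\end{equation}

For the opposite bound, consider nonparallel pairs with $x_{12}=x_{34}=x$ and largest cross level $k$. Then $\nu(\eta_{12}\eta_{34})$ is the second moment of the conditional expectation of $\eta_{12}$ given the history of one replica up to level $k$. It increases with $k$ and is at most $\nu(\eta_{12}^2)$. By Theorem \ref{T:main} for a single block and $t=z$, the same holds for $G_z$. The increments in $k$ are the $\alpha_j^G(y,y)$ multiplied by $4$ or $1$, so
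\begin{equation}\label{low}
v_z(x,\kappa)\ge\hat\alpha^G_{i_0}(y,y).
\end{equation}

Let $(Z_{y'})$ be a centered Gaussian vector with covariance $\hat\alpha_i$. Then $\Pi_i$ is its conditional covariance after it is observed with independent errors of variances $1/A_i(y')$. Therefore
\begin{equation}\label{krig}
\Pi_i(y,y)=\min_\rho\Big\{\Var\Big(Z_y-\sum_{y'}\rho_{y'}Z_{y'}\Big)+\sum_{y'}\frac{\rho_{y'}^2D_i(y')}{z\,w_i(y')}\Big\}.
\end{equation}
By \eqref{opt} and \eqref{chi}, for $y'\ge i_0$,
\begin{equation}\label{Dsize}
D_i(y')=\omega+z\,\E\big[\chi_{y'}(\chi_{y'}-\chi_{i\vee y'})\big]\asymp\omega+\big(q(k_i)-q(k_{y'})\big)_+ .
\end{equation}

\emph{Case (1).} On the cells of the top atom, $Z$ is constant and $D_i=\omega$. Taking $\rho$ uniform on these cells gives $\Pi_i(y,y)\lesssim\omega$. So $v_z\lesssim\omega^{-1}$ by \eqref{up}. Conversely, the last sum in \eqref{vsum} equals $\gamma^G_{JJ}(y)=1/(\beta^2\omega)$, and the other two are nonnegative.

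\emph{Case (2).} Near $x$ the function $q$ is bi-Lipschitz. Lemma \ref{L:bare}(4) gives $\Var(Z_y-Z_{y'})\lesssim|k_y-k_{y'}|$. Take $\rho$ uniform on the levels $[x,x+\ell]$, where $\ell=c\,D_i(y)^{1/2}$. There $D_i\lesssim D_i(y)$ by \eqref{Dsize}. Hence $\Pi_i(y,y)\lesssim D_i(y)^{1/2}$ and $\hat\alpha_i^G(y,y)\lesssim\omega^{-3/2}$. Now use \eqref{up}.

For the lower bound take $i=i_0$, and keep only the term $j=J$ of $\hat\alpha_i$. The variance in \eqref{krig} is then at least $\E[L^2\cosh^{-2}X_{q_+}]$, where
\begin{gather*}
L=M_y-\sum_{y'}\rho_{y'}M_{y'}=\text{const}+\int_0^{q_+}a(s)\,dM_s,\\
a(s)=\one\{s<q(x)\}-\sum_{y':\,q(k_{y'})>s}\rho_{y'} .
\end{gather*}
We have $\E L^2\gtrsim\int a^2$ and $\E L^4\lesssim(\E L^2)^2$. Since $\cosh X_{q_+}$ has all moments, H\"older's inequality gives $\E[L^2\cosh^{-2}X_{q_+}]\gtrsim\int a^2$.

Consider the cells within distance $\sqrt\omega$ of $x$. If $\sum|\rho_{y'}|\ge\frac12$ over these cells, the last term of \eqref{krig} is $\gtrsim\sqrt\omega$ by Cauchy--Schwarz. Otherwise $|a|\ge\frac14$ on an interval of length $\asymp\sqrt\omega$ on one side of $q(x)$. In both cases $\Pi_{i_0}(y,y)\gtrsim\sqrt\omega$. Since $D_{i_0}(y)=\omega$, \eqref{low} gives $v_z\gtrsim\omega^{-3/2}$.

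\emph{Case (3).} Here $M_0=0$, so $\alpha^G_j(0,0)=0$ for $j\ge1$. If all levels between four replicas are $0$, then $\nu(\eta_{12}\eta_{34})=0$, because one replica can be flipped independently of the others. Hence $G_z(12,12)=\lim_J\sum_{j,l}\gamma^G_{jl}(0)$.

By \eqref{opt}, $\bar\chi(s):=\E\varphi''(s,X_s)=\beta^{-1}-\int_0^s\zeta$ on $[0,q_+]$, and $\bar\chi(q_+)=1-q_+$. Also $\hat\gamma_{ii'}(0)=\bar\chi(q(k_i))\bar\chi(q(k_{i'}))$. Expanding \eqref{prop} in powers of $z$ gives
\[
G_z(12,12)=\sum_{r\ge1}z^{r-1}\Big(r\int_0^{q_+}\bar\chi(s)^{r-1}\,ds+(1-q_+)^r\Big)^2 .
\]
It is shown in \cite{AL1} that $\zeta(s)\asymp s$ near $0$ (see Section 1.2, Step 4, there). The bracket is therefore $\asymp\sqrt r\,\beta^{-r}$, and the sum is $\asymp\omega^{-2}$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{L:conc} by showing that no event of subexponentially small probability can move the overlap. We argue along subsequences, and allow $t=t_N$ to converge in $[0,t_0]$.

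\subsection*{Free energy bounds}
Regard $k\in\{1,2\}$ replicas as one system, restricted to configurations whose $k\times k$ overlap matrix in block $u$ is $U_u$. Let $\pi_u(x)$ be the covariance path of its cascade field in block $u$, and let $F$ be its mean free energy.

Let $\vartheta_u(x)$ be nondecreasing paths of positive semidefinite $k\times k$ matrices, with left limits $\vartheta_u(1)$. Put $\Theta(\vartheta)=\sum_{a,b\le k}\langle\vartheta_{ab},V\vartheta_{ab}\rangle$. Since $V\ge0$, Guerra's interpolation (\cite{Guerra}, \cite[Section 15.7]{Tal-book2}) gives
\begin{multline}\label{GT}
\frac FN\le\sum_u\big[\psi_k(\pi_u+t(V\vartheta)_u;\lambda_u)-\lambda_uU_{u,12}\big]\\
+\frac t4\Big[\Theta(U-\vartheta(1))-\Theta(\vartheta(1))+\int_0^1\Theta(\vartheta)\,dx\Big].
\end{multline}
Here $\psi_k$ is the free energy of $k$ spins in the field $h$, in a cascade field with the given path, and with an extra energy $\lambda_u\sigma^1\sigma^2$. The $\lambda_u$ are arbitrary and are absent if $k=1$.

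For $k=1$ and $\vartheta=q$, call the right side $\mathcal U(\pi)$. By \eqref{opt}, its derivative at $\pi=\tau q$ in a direction $\dot\pi$ is
\begin{equation}\label{dU}
\frac12\sum_u\Big(\dot\pi_u(1)-\int_0^1\dot\pi_u\,q\,dx\Big).
\end{equation}
Moreover,
\begin{equation}\label{par}
\E\Phi(0,0)=N\,\mathcal U(\tau q)-o(N).
\end{equation}
Indeed, replacing $V$ by the identity lowers the free energy, because $1-V\ge0$. For independent blocks the deficit in Guerra's bound increases with $t$, and at $t=\beta^2$ it is $o(N)$ by the Parisi formula.

\subsection*{Tilts}
Let $P$ be the joint law of the couplings, $Y$ and $\sigma$. Put $m_s=\nabla\Phi(s,Y_s)$, the conditional mean of $\sigma$ given the history $\mathcal F_s$. We allow $\mathcal F$ to be enlarged to a filtration $\mathcal G$ by revealing further variables at finitely many deterministic times. Under $P$, each of them must be conditionally independent of the future of $(Y,\sigma)$ given the past.

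A \emph{tilt} is a sequence of laws $Q$ on such a space with relative entropy $o(N)$ with respect to $P$. Under a tilt,
\[
dY=\tau(\zeta m+e)\,ds+\sqrt\tau\,dB,\qquad \E_Q\int|e|^2ds=o(N),
\]
where $B$ is a $\mathcal G$-Brownian motion. Put $\tilde m_s=\E_Q[\sigma|\mathcal G_s]$. For any distribution function $\zeta'$ define
\[
\mathcal J(\zeta')=\E_Q\Big[\sqrt tH(\sigma)+(\sqrt\tau B_{q_+}+h)\cdot\sigma+\frac\tau2\int_0^{q_+}\zeta'|\tilde m|^2ds\Big]+\operatorname{Ent}_Q(\sigma|\mathcal G_{q_+}),
\]
where $\operatorname{Ent}$ is conditional Shannon entropy. Let $\Phi^{\zeta'}$ be the solution with $\zeta'$ in place of $\zeta$.

\begin{lemma}\label{L:tilt}
For every tilt,
\begin{align}
\mathcal J(\zeta')&\le\E\Phi^{\zeta'}(0,0)+o(N),\label{J1}\\
\mathcal J(\zeta)&=\E\Phi(0,0)+\frac\tau2\E_Q\int\zeta|m-\tilde m|^2ds+o(N).\label{J2}
\end{align}
The bound \eqref{J1} persists if the sum defining $\Phi^{\zeta'}$ is restricted to a deterministic set that carries $Q$. It also persists if the increments of the field in block $u$ are multiplied by a deterministic function of $s$, provided that $dB_u$ and $\tilde m_u$ are multiplied by the same function in $\mathcal J$.
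\end{lemma}

\begin{proof}
By Gaussian concentration, $\E_Q\Phi^{\zeta'}(0,0)=\E\Phi^{\zeta'}(0,0)+o(N)$. It\^o's formula along $Y'=\sqrt\tau B+\tau\int\zeta'\tilde m$ gives
\[
\E_Q\Phi^{\zeta'}(q_+,Y'_{q_+})\le\E_Q\Phi^{\zeta'}(0,0)+\frac\tau2\E_Q\int\zeta'|\tilde m|^2ds .
\]
By the Gibbs variational principle, the left side is at least the mean energy of $\sigma$ in the field $Y'+h$ plus its conditional entropy. This proves \eqref{J1}, and the variants have the same proof.

Along $Y$ itself, the Gibbs principle holds with equality up to a conditional relative entropy, which is $o(N)$. It\^o's formula gives
\[
\E_Q\Phi(q_+,Y_{q_+})=\E_Q\Phi(0,0)+\frac\tau2\E_Q\int\zeta|m|^2ds+o(N).
\]
Also $\E_QY_{q_+}\cdot\sigma=\sqrt\tau\,\E_QB_{q_+}\cdot\sigma+\tau\E_Q\int\zeta\,m\cdot\tilde m\,ds+o(N)$. Together these give \eqref{J2}.
\end{proof}

\begin{lemma}\label{L:rigid}
For every tilt, along a subsequence, $\E_Q|m_s-\tilde m_s|^2=o(N)$ for almost every $s\in(q_-,q_+)$. For all $s\in(q_-,q_+)$ and all blocks $u$,
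\[
\tilde r_u(s):=N^{-1}\E_Q|\tilde m_{u,s}|^2\longrightarrow s .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{J1} and \eqref{J2} with $\zeta'=\zeta$.

By \eqref{par} and \eqref{J2}, $\mathcal J(\zeta)\ge N\mathcal U(\tau q)-o(N)$. By \eqref{J1} and \eqref{GT}, $\mathcal J\le N\mathcal U+o(N)$ for each perturbed field. So for any perturbation that is allowed with both signs, the derivative of $\mathcal J/N$ converges to that of $\mathcal U$. We use two perturbations.

First take $\zeta'=\zeta+\theta f$, where $f$ is smooth and supported where the density of $\mu$ is positive. By \eqref{dU},
\[
\int f\sum_u\tilde r_u\,ds\to|\Lambda|\int f(s)\,s\,ds .
\]
The $\tilde r_u$ are nondecreasing, and the density is positive on a dense set. Hence
\begin{equation}\label{sum}
\sum_u\tilde r_u(s)\to|\Lambda|s\qquad(q_-<s<q_+).
\end{equation}

Next multiply the increments of the field in block $u$ by $1+\theta\one_I(s)$, for an interval $I$. Let $Y_u(I)$ be the increment of $Y_u$ over $I$. By \eqref{dU} and the first claim,
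\begin{equation}\label{lin}
\frac1N\E_Q\,\sigma_u\cdot Y_u(I)\to\tau\int_I\Big(1-\int_{(s',q_+]}s''\,\mu(ds'')\Big)ds' .
\end{equation}
Conditioning $P$ on an event of probability $e^{-o(N)}$ produces a tilt. So under $P$, the variable $N^{-1}\sigma_u\cdot Y_u(I)$ is within any fixed $\epsilon$ of this limit except with exponentially small probability. Its second moment is bounded, so the same is true of its conditional expectation given $\mathcal F_s$.

It\^o's formula for $\nabla\Phi$ and $\nabla^2\Phi$ gives
\[
\nabla^2\Phi(s,Y_s)=\zeta(s)\Cov(\sigma|\mathcal F_s)+\int_{(s,q_+]}\E_P\big[\Cov(\sigma|\mathcal F_{s'})\,\big|\,\mathcal F_s\big]\,\mu(ds').
\]
Therefore, for $s\le\min I$,
\[
\E_P[\sigma_u\cdot Y_u(I)|\mathcal F_s]=\tau\int_I\E_P\Big[N-\int_{(s',q_+]}|m_{u,s''}|^2\mu(ds'')\Bigm|\mathcal F_s\Big]ds' .
\]
Subtract these identities for $I=[s,s+\delta]$ and $I=[s+\delta,s+2\delta]$, and compare with \eqref{lin}. Since $|m_u|^2$ is a submartingale, we obtain $|m_{u,s}|^2\le N(s+3\delta)$ except with exponentially small $P$-probability. Such an exception also has vanishing probability under every tilt.

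With the first claim, this gives $\limsup\tilde r_u(s)\le s$ for almost every $s$, and by monotonicity for every $s\in(q_-,q_+)$. Now \eqref{sum} completes the proof.
\end{proof}

\subsection*{The ends of the support}
Call $r\in[-1,1]^\Lambda$ \emph{attainable at $s_0$} if, along a subsequence, there are pairs of replicas with $q(x_{12})\to s_0$ and vectors $r_N\to r$ such that $P(R_{12}=r_N)\ge e^{-o(N)}$.

\begin{lemma}\label{L:ends}
\textup{(a)} If $r$ is attainable at $q_+$ and $r_u\ge q_+$ for all $u$, then $r\equiv q_+$.

\textup{(b)} If $r$ is attainable at $q_-$ and $|r_u|\le q_-$ for all $u$, then $r\equiv q_-$.
\end{lemma}

\begin{proof}
Regard the pair as one system. Its noise is shared, with exponent $\zeta/2$, until the branching time. Afterwards the noises are independent, with exponent $\zeta$. The corresponding equation is solved by $\Phi(s,Y^1)+\Phi(s,Y^2)$, and Lemma \ref{L:tilt} applies with the same proof.

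Take $Q=P(\,\cdot\,|R_{12}=r_N)$. Then \eqref{J1}, \eqref{J2} and \eqref{par} show that the restricted free energy is at least $2N\mathcal U(\tau q)-o(N)$. Moving the branching time to $q_\pm$ changes it by $o(N)$. It therefore suffices to make the right side of \eqref{GT} strictly smaller than $2\mathcal U(\tau q)$. Let $\mathbb 1$ denote the $2\times2$ matrix of ones.

(a) Let $v=r-q_+$, and suppose that $v\ne0$. Here $\pi(x)=\tau q(2x\wedge1)\mathbb 1$. For $\theta\in[\frac12,1)$ take
\[
\vartheta_u(x)=\big(q(2x\wedge1)+v_u\one\{x\ge\theta\}\big)\mathbb 1 .
\]
At $\theta=\frac12$ and $\lambda=0$ the bound equals $2\mathcal U(\tau q)$. With $\ell_u=t(Vv)_u/\beta^2$, its right derivative in $\theta$ is
\[
2\beta^2\sum_u\int_{q_+}^{q_++\ell_u}(\Gamma(s)-q_+)\,ds-t\langle v,Vv\rangle .
\]
By \eqref{opt} and $V^2\le V$, this is at most
\[
\beta^2\sum_u\ell_u^2-t\langle v,Vv\rangle\le-t(1-t/\beta^2)\langle v,Vv\rangle .
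\]
Since $v\ge0$ and $V$ has nonnegative entries and a positive diagonal, this is negative if $t>0$. If $t=0$, the derivative in $\lambda_u$ is $-v_u$, which is nonzero for some $u$.

(b) There is nothing to prove if $q_-=0$. Otherwise, $\pi(x)$ has diagonal entries $\tau q(x)$ and off-diagonal entries $\tau q_-$. Let $\vartheta_u(x)$ have diagonal entries $q(x)$ and off-diagonal entries $r_u$. At $\lambda=0$ the bound equals $2\mathcal U(\tau q)$. Its derivative in $\lambda_u$ is $f(\tau q_-+t(Vr)_u)-r_u$, where
\[
f(c)=\E\,\varphi'(q_-,X^1)\varphi'(q_-,X^2)
\]
and $X^1,X^2$ are Gaussian with mean $h$, variance $\beta^2q_-$ and covariance $c$. By \eqref{opt} and Cauchy--Schwarz, $f(\beta^2q_-)=q_-$ and $|f'|\le\beta^{-2}$. At a block where $r_u$ is smallest, the derivative is therefore at least $(1-t/\beta^2)(q_--r_u)$. This is positive unless $r\equiv q_-$.
\end{proof}

\begin{lemma}\label{L:top}
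For every tilt and every block $u$, we have $\tilde r_u(q_+)\to q_+$.
\end{lemma}

\begin{proof}
The lower bound follows from Lemma \ref{L:rigid} and monotonicity. Suppose that $\tilde r_u(q_+)\ge q_++\epsilon$ along a subsequence.

At time $q_+$, reveal a uniformly chosen number, at most $\sqrt N$, of uniformly chosen coordinates of $\sigma$. This can only increase $\tilde r_u(q_+)$. The law is still a tilt, if under $P$ the revealed values are taken to be independent uniform signs. By the pinning lemma \cite{Montanari}, the conditional covariance matrix of $\sigma$ now has mean squared Frobenius norm $o(N^2)$.

Let $\sigma^1,\sigma^2$ be conditionally independent copies of $\sigma$ given $\mathcal G_{q_+}$. Then $R^v_{12}-N^{-1}|\tilde m_{v,q_+}|^2\to0$ in probability for each block $v$. Their law has relative entropy $o(N)$ with respect to that of two replicas branching at $q_+$.

For every $v$ and $\delta>0$, the event $\{|\tilde m_{v,q_+}|^2<N(q_+-\delta)\}$ has $Q$-probability tending to zero. Otherwise, conditioning on it would give a tilt with the same $\tilde m_{q_+}$, contrary to the lower bound. So a subsequential limit law of $R_{12}$ has in its support a point $r$ with $r_v\ge q_+$ for all $v$ and $r_u>q_+$.

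By the entropy inequality, each neighbourhood of $r$ has $P$-probability at least $e^{-o(N)}$. The overlap takes only polynomially many values, so $r$ is attainable at $q_+$. This contradicts Lemma \ref{L:ends}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:conc}]
If the lemma fails, some $r\not\equiv s_0$ is attainable at some $s_0\in[q_-,q_+]$. Let $Q=P(\,\cdot\,|R_{12}=r_N)$. For each replica, enlarge its filtration at the branching time by the whole trajectory and the spins of the other replica. This gives two tilts, with conditional means $\tilde m^1$ and $\tilde m^2$. Fix a block $u$ and omit it from the notation.

Suppose that $s_0>q_-$. Choose $s<s_0$ close to $s_0$ and outside the null set of Lemma \ref{L:rigid}. Choose $s'>s_0$ close to $s_0$, or $s'=q_+$ if $s_0=q_+$. Since $\sigma^2$ is known at time $s'$,
\[
Nr_{N,u}=\E_Q\,\tilde m^1_{s'}\cdot\sigma^2 .
\]
By Lemmas \ref{L:rigid} and \ref{L:top} and the martingale property,
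\[
\E_Q|\tilde m^1_{s'}-\tilde m^1_s|^2=N(s'-s)+o(N).
\]
At time $s$ the replicas have a common history, and both $\tilde m^1_s$ and $\tilde m^2_s$ are within $o(\sqrt N)$ of $m_s$ in mean square. Hence
\[
r_u=\lim N^{-1}\E_Q\,\tilde m_s^1\cdot\tilde m_s^2+O(\sqrt{s'-s})=s+O(\sqrt{s'-s}).
\]
Letting $s,s'\to s_0$ gives $r_u=s_0$ for every $u$, a contradiction.

Suppose that $s_0=q_-$, and take $s'>q_-$ outside the null set. In $\E_Q\,\tilde m^1_{s'}\cdot\sigma^2$ we may replace $\tilde m^1_{s'}$ by $m^1_{s'}$ at a cost $o(N)$. This vector is measurable in the enlarged filtration of the second replica, so we may then replace $\sigma^2$ by $\tilde m^2_{s'}$. Lemma \ref{L:rigid} and Cauchy--Schwarz give $|r_u|\le s'$. Thus $|r_u|\le q_-$ for every $u$, and Lemma \ref{L:ends}(b) gives $r\equiv q_-$, again a contradiction.
\end{proof}

\end{document}
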